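\documentclass{article}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newenvironment{proof}{\par\addvspace\topsep\noindent{\it Proof.}
\ignorespaces}{\hspace*{\fill}$\Box$\par\addvspace\topsep}

\begin{document}

\title{Deformation complexes, semisimplicial sets and Ocneanu rigidity for $n$-categories}
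\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Ocneanu rigidity in every categorical dimension. Over an algebraically closed field of characteristic zero, a finite semisimple $n$-category has no nontrivial deformation, and it comes by extension of scalars from a unique one over $\Qbar$. The same holds for functors between such $n$-categories, and for fusion $n$-categories and their braided and sylleptic variants. We first extend the deformation complex of a pseudofunctor to functors between finite semisimple $n$-categories. For $n\geq 3$ it is the cochain complex of a semisimplicial set. We then show by a counting argument that this set has no rational cohomology in positive degrees. Finally, we prove that all obstructions to descent lie in these cohomology groups. No pivotal structure, separability hypothesis or classification is used.
\end{abstract}

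\section{Introduction}

In \cite{El1,El2}, Elgueta attached a cochain complex $X^\bullet(F)$ to a linear pseudofunctor $F$ between 2-categories. He showed that $H^2$ describes the first order deformations of its composition constraints and that $H^3$ contains the obstructions to extending them. This generalizes the theory of Davydov \cite{Da} and Yetter \cite{Ye}. It belongs to a program, going back to Crane and Frenkel \cite{CF} and Crane and Yetter \cite{CY}, of deforming higher categories in order to obtain invariants of manifolds of dimension four and more. Elgueta also asked for a description of deformations that takes all levels of the structure into account. Behind this lies the question of which higher categories can be deformed at all. The purpose of this paper is to answer it, in all dimensions, for finite semisimple higher categories, the kind from which state sums are built.

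For monoidal categories the answer is known as Ocneanu rigidity. Etingof, Nikshych and Ostrik \cite{ENO}, following Ocneanu, Blanchard and Wassermann, proved that in characteristic zero multifusion categories and their tensor functors have no deformations and are defined over $\Qbar$. Recent extensions allow coefficients or deal with separable algebras \cite{GHS,FGSW,AGP}. One dimension higher, rigidity of the fusion 2-categories of Douglas and Reutter \cite{DR} was deduced in \cite{D+} from their classification. General results relating deformations of higher categories to Hochschild cohomology can be found in \cite{Ch,Iw}. Fusion $n$-categories for arbitrary $n$ are now in use in the theory of topological phases \cite{GJF,JF,KZ}, but we know of no earlier proof of their rigidity for $n\geq3$.

We call a linear $n$-category {\it finite semisimple} if its morphisms of dimension less than $n$ have adjoints, its categories of $(n-1)$-morphisms are finite semisimple, and it has finitely many components at each level (Definition~\ref{def:fs}). Our main result, Theorem~\ref{thm:main}, implies the following.

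\medskip
\noindent{\it Let $k$ be an algebraically closed field of characteristic zero and $R$ a strictly henselian local $k$-algebra. For every $n\geq2$, extension of scalars from $k$ to $R$ is a bijection on equivalence classes of finite semisimple $n$-categories, and on equivalence classes of functors between them.}
\medskip

For $R=k[[h]]$, this says that every deformation is trivial, whichever parts of the structure are deformed. For $k=\Qbar$ and $R=\mathbb C$, it says that everything is defined over the algebraic numbers. The two cases together show that algebraic families have equivalent fibres.

The classical proof averages a cocycle over the simple objects, with quantum dimensions as weights, and then divides by the global dimension. To imitate it one would need a calculus of traces in weak $n$-categories and the nonvanishing of higher global dimensions. We avoid both. For $n\geq3$ the top-dimensional endomorphisms of a 1-morphism commute, and this turns the deformation complex into the cochain complex of a semisimplicial set. We show that the number of ways of adding a given last vertex to a simplex is bounded, and that it can only grow with the simplex. Where it is maximal, as in a Galois closure, the right weights are uniform, and they determine all the others. The bound comes from shrinking a 1-morphism to an $(n-1)$-morphism by means of adjunctions. We learned this device from Johnson-Freyd and Yu \cite{JFY}, and the notion of component from \cite{DR}.

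The sections are arranged as follows. Section 2 contains the definitions. In Section 3 we construct the deformation complex, and in Section 4 we prove that it is acyclic. Section 5 deduces the case $n=2$ of the main theorem from \cite{ENO}, in the form needed to start an induction. In Section 6 we use associahedra and multiplihedra to locate the obstructions met in passing from $n-1$ to $n$. The main theorem and its consequences are proved in Section 7.

\section{Preliminaries}

Throughout, $k$ and $K$ are algebraically closed fields of characteristic zero.

For a commutative ring $R$, let $\Cat_0(R)$ be the category of finitely generated projective $R$-modules. Let $\Cat_n(R)$ be the symmetric monoidal $\infty$-category of small complete $\infty$-categories enriched in $\Cat_{n-1}(R)$, in the sense of Gepner and Haugseng \cite{GH}. We call its objects {\it $n$-categories over $R$} and its morphisms {\it functors}. All these notions are weak. For $n=2$ they are the linear bicategories, and the mapping space $\Map(\A,\B)$ is the 2-groupoid of linear pseudofunctors, pseudonatural equivalences and invertible modifications.

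We write $\one$ for the monoidal unit and $\iota\A=\Map(\one,\A)$ for the space of objects. Objects count as 0-morphisms. For $j<n$, every $j$-morphism of $\A\otimes\A'$ is equivalent to a pair of $j$-morphisms. A homomorphism $R\to R'$ gives a symmetric monoidal functor $\A\mapsto\A_{R'}$, which extends scalars in the modules of $n$-morphisms. Up to equivalence, it creates no new $j$-morphisms for $j<n$.

Let $n\geq2$. For a $j$-morphism $\alpha$ with $j<n$, let $Z(\alpha)$ be the endomorphism algebra of the iterated identity $(n-1)$-morphism of $\alpha$. Thus $Z(\alpha)=\End(\alpha)$ if $j=n-1$, while for $j\leq n-2$ the algebra $Z(\alpha)=Z(\id_\alpha)$ is commutative. For an object $x$ we have
\begin{equation}\label{eq:pin}
\pi_n(\iota\A,x)=Z(x)^\times.
\end{equation}
A functor $G$ induces homomorphisms $Z(\alpha)\to Z(G\alpha)$. The composition functors thus give {\it whiskering maps} $Z(b)\to Z(cb)\leftarrow Z(c)$. In particular, a 1-morphism $u:x\to y$ has {\it source} and {\it target maps}
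$$
Z(x)\longrightarrow Z(u)\longleftarrow Z(y),
$$
whose images are central. We omit these two maps from the notation. They are isomorphisms when $u$ is an equivalence, and we use this to suppress associativity constraints and the constraints of functors. All of this also applies inside the hom-categories.

Adjoints are understood in the homotopy 2-category.

\begin{lem}\label{lem:mate}
Let $b:w\to x$ and $c:x\to y$ be 1-morphisms, and let $\eta:\id_x\to c^Rc$ be the unit of an adjunction $c\dashv c^R$. If $n\geq3$, the composite
$$
Z(cb)\longrightarrow Z(c^Rcb)\longrightarrow Z(\eta b)
$$
of whiskering and the target map is an isomorphism of $Z(b)$-algebras, where $Z(b)$ acts on $Z(\eta b)$ by the source map. If $n=2$, there is an isomorphism of right $Z(b)$-modules $Z(cb)\cong\Hom(b,c^Rcb)$. These isomorphisms commute with functors and with whiskering on the right.

The mirror statement holds for a composite $bc$ and the unit $\id\to cc^L$ of an adjunction $c^L\dashv c$.
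\end{lem}

\begin{proof}
The formula $\varphi\mapsto(c^R\varphi)\cdot(\eta b)$ defines a functor of $(n-2)$-categories $\Hom(cb,cb)\to\Hom(b,c^Rcb)$. It is an equivalence by the triangle identities. If $n\geq3$, it sends the identity to $\eta b$, and we apply $Z$. Linearity over $Z(b)$ is the interchange law, and the compatibilities are visible in the formula.
\end{proof}

A category over $K$ is {\it finite semisimple} if its additive and idempotent completion is semisimple with finitely many simple objects. We call an $n$-category {\it locally semisimple} if all its categories of $(n-1)$-morphisms are finite semisimple. In that case
$$
Z(\alpha)=K^{S(\alpha)}
$$
for every $j$-morphism $\alpha$ with $j\leq n-2$, where $S(\alpha)$ is the finite set of primitive idempotents. Its elements should be thought of as the simple summands of $\alpha$. Given a homomorphism $g:Z(\alpha)\to Z(\beta)$ between two such algebras, each $f\in S(\beta)$ satisfies $g(e)f\neq0$ for exactly one $e\in S(\alpha)$. We say that $f$ {\it lies over} $e$.

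\begin{defn}
Let $G:\A\to\B$ be a functor between locally semisimple $n$-categories, $n\geq2$. A {\sl point} of $G$ is a pair $(x,e)$, with $x$ an object of $\A$ and $e\in S(Gx)$. A 1-morphism $u:x\to y$ {\sl links} $(x,e)$ and $(y,f)$ if $ef\neq0$ in $Z(Gu)$. The classes of the equivalence relation generated by links are the {\sl components} of $G$. We denote their set by $\pi(G)$, and put $\pi(\A)=\pi(\id_\A)$.
\end{defn}

\begin{defn}\label{def:fs}
For $n\geq2$, an $n$-category $\A$ over $K$ is {\sl finite semisimple} if
\begin{itemize}
\item[(i)] each $\A(x,y)$ is a finite semisimple $(n-1)$-category;
\item[(ii)] each 1-morphism has a left and a right adjoint;
\item[(iii)] the set $\pi(\A)$ is finite.
\end{itemize}
\end{defn}

Examples are the delooping of a multifusion category ($n=2$), the finite semisimple 2-categories of \cite{DR}, and the delooping of a fusion 2-category ($n=3$). Conditions (i)--(iii) are among the basic properties of the separable $n$-categories, and of the deloopings of the multifusion $(n-1)$-categories, considered in \cite{GJF,JF,KZ}. We do not assume that direct sums or condensations exist, nor that $\A$ is dualizable.

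\begin{lem}\label{lem:basic}
Finite semisimple $n$-categories are closed under tensor products. If $k\subset K$, an $n$-category $\A$ over $k$ is finite semisimple if and only if $\A_K$ is.
\end{lem}

\begin{proof}
Adjoints of pairs are pairs of adjoints, and $\pi(\A)\times\pi(\A')$ maps onto $\pi(\A\otimes\A')$. This gives the first claim by induction.

For the second, local semisimplicity, points and links are unchanged by the field extension. By the Nullstellensatz, two $(n-1)$-morphisms that are isomorphic, or adjoint, over $K$ are so over $k$. Descending induction then shows, for every $j<n$, that $j$-morphisms which are equivalent over $K$ are equivalent over $k$. For $j\leq n-2$, the unit and counit of an adjunction between $j$-morphisms of $\A_K$ come from $\A$, and the triangle identities hold in $\A$ by what was just said.
\end{proof}

From now on, $R$ is a strictly henselian local $k$-algebra with residue field $K$. Examples are $k[[h]]$, $k[h]/(h^r)$ and any algebraically closed extension of $k$. We put
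$$
Q=R^\times/k^\times.
$$
The group $R^\times$ is divisible by Hensel's lemma, and an element with a power in $k^\times$ lies in $k^\times$. Hence {\it $Q$ is a rational vector space}.

An $n$-category $\A$ over $R$ is called {\it finite semisimple} if its reduction $\A_K$ is. So every flat deformation of a finite semisimple $n$-category is included. Idempotents and matrix units lift from $K$ to $R$. Therefore the completion of a finite semisimple category over $R$ is a finite product of copies of $\Cat_0(R)$, and the sets $S(\alpha)$ and $\pi(G)$ can be computed over $R$ or over $K$ indifferently.

\section{Deformation complex of a functor}

Let $F:\A\to\B$ be a functor between finite semisimple $n$-categories over $K$. Fix a set of objects of $\A$ meeting every equivalence class. Each sequence $\x=(x_0,\dots,x_p)$ in this set gives a functor of $(n-1)$-categories
\begin{equation}\label{eq:Fx}
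F_\x:\A(x_0,x_1)\otimes\cdots\otimes\A(x_{p-1},x_p)\longrightarrow\B(Fx_0,Fx_p),
\end{equation}
sending $(c_1,\dots,c_p)$ to $F(c_p\cdots c_1)$. For $p=0$, its source is $\one$ and it picks out the identity of $Fx_0$.

For $n=2$, the deformation complex is
$$
X^p(F)=\prod_{\x}\End(F_\x),\qquad p\geq0.
$$
Its inner cofaces compose two neighbouring arguments, and its two outer cofaces are whiskerings. In positive degrees this is the complex of \cite{El2}, with the padding operators suppressed. We shall use the following result of \cite[Theorem 2.27]{ENO}: {\it the deformation complex of a unital tensor functor between multifusion categories over $K$ has no cohomology in positive degrees.} For a finite set $S$ of objects, the completions of $\bigoplus_{x,y\in S}\A(x,y)$ and $\bigoplus_{x,y\in S}\B(Fx,Fy)$ are multifusion categories. Hence
\begin{equation}\label{eq:ENO}
H^i(X^\bullet(F|_S))=0\qquad(n=2,\ i>0).
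\end{equation}

Now let $n\geq3$. The analogue of an element of $\End(F_\x)$ is a family $\varphi(c)\in Z(F_\x c)$ such that $\varphi(c)=\varphi(c')$ in $Z(F_\x u)$ for every 1-morphism $u:c\to c'$. Such a family is just a function on $\pi(F_\x)$. This leads to the next definition.

\begin{defn}
For $n\geq3$, the {\sl semisimplicial set of $F$} has $p$-simplices
$$
Y_p(F)=\coprod_{\x=(x_0,\dots,x_p)}\pi(F_\x).
$$
We write them as $[c_1,\dots,c_p;e]$, with $e\in S(F(c_p\cdots c_1))$. For $0<i<p$, the face $d_i$ composes $c_i$ and $c_{i+1}$ and keeps $e$. The faces $d_0$ and $d_p$ omit $c_1$ and $c_p$ respectively, and replace $e$ by the idempotent over which it lies. The {\sl deformation complex} of $F$ is $X^\bullet(F)=C^\bullet(Y(F),K)$.
\end{defn}

The faces are well defined. For instance, suppose that $(u_1,\dots,u_p)$ links $e$ and $e'$, and that these lie over $\bar e$ and $\bar e'$ when the last argument is omitted. Whiskering sends $\bar e\bar e'$ to an idempotent whose product with $ee'$ is $ee'\neq0$. So $(u_1,\dots,u_{p-1})$ links $\bar e$ and $\bar e'$. The semisimplicial identities follow from the associativity of composition and whiskering.

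The vertices of $Y(F)$ are the points of $F$, and two vertices are joined by an edge exactly when they are linked. Therefore
\begin{equation}\label{eq:H0}
H^0(Y(F),M)=M^{\pi(F)}
\end{equation}
for every abelian group $M$.

\begin{ex}\label{ex:group}
{\rm A group $\Gamma$ and a class in $H^{n+1}(\Gamma,K^\times)$ define an $n$-category with one object, whose 1-morphisms are the elements of $\Gamma$. For its identity functor, $Y$ is the nerve of $\Gamma$. This $n$-category is finite semisimple when $\Gamma$ is finite. For $\Gamma=\mathbb Z^{n+1}$ one gets a nonconstant family parametrized by $K^\times$, so the finiteness of components in the hom-categories cannot be dropped.}
\end{ex}

\section{Acyclicity of the deformation complex}

In this section all higher categories are finite semisimple over $K$. We start with two consequences of Lemma~\ref{lem:mate}.

\begin{lem}\label{lem:lift}
Let $G:\A\to\B$ be a functor of $n$-categories, $n\geq2$, and let $u:x\to y$ be a 1-morphism of $\A$.
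\begin{itemize}
\item[(a)] The multiplication map $Z(u)\otimes_{Z(x)}Z(Gx)\to Z(Gu)$ is injective, and likewise with $y$ in place of $x$.
\item[(b)] Suppose that $u$ links $e\in S(x)$ and $e'\in S(y)$. Then every $f\in S(Gx)$ over $e$ is linked by $u$ to some $f'\in S(Gy)$ over $e'$, and conversely.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\eta:\id_x\to L=u^Ru$ be the unit. Suppose first that $n=2$. By semisimplicity, the evaluation map
$$
\Hom(\id_x,L)\otimes_{Z(x)}\id_x\longrightarrow L
$$
is a split monomorphism in the completion of $\A(x,x)$. Apply $G$ and then $\Hom(\id_{Gx},-)$. The result is injective, and it is the map in the statement by Lemma~\ref{lem:mate}.

If $n\geq3$, the same lemma identifies the map in the statement with
$$
Z(\eta)\otimes_{Z(\id_x)}Z(G\id_x)\longrightarrow Z(G\eta).
$$
This is injective by induction, applied to $G:\A(x,x)\to\B(Gx,Gx)$. For $y$, use the unit $\id_y\to uu^L$.

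(b) The tensor $ee'\otimes f$ is nonzero, so $G(ee')f\neq0$ by (a). Choose $f'\in S(Gy)$ with $G(ee')ff'\neq0$. Then $ff'\neq0$ and $f'$ lies over $e'$. The converse is symmetric.
\end{proof}

\begin{lem}\label{lem:bound}
Let $c:x\to y$ be a 1-morphism in an $n$-category, $n\geq3$. There is a number $N(c)$ such that, for every 1-morphism $b:w\to x$ and every $e\in S(b)$, at most $N(c)$ elements of $S(cb)$ lie over $e$.
\end{lem}

\begin{proof}
Put $u_1=c$. For $1\leq j\leq n-2$, let $u_{j+1}:\id\to u_j^Ru_j$ be the unit of an adjunction. Then $L=u_{n-1}^Ru_{n-1}$ is an endomorphism of the identity $(n-2)$-morphism of $x$. After completion, these endomorphisms form a multifusion category $\Omega$, which does not depend on $b$. Choose $N(c)$ such that $L^{\otimes r}$ has length at most $N(c)^r$ in $\Omega$ for all $r\geq1$.

Whiskering with $b$ preserves adjunctions. So repeated use of Lemma~\ref{lem:mate} gives isomorphisms of $Z(b)$-modules
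$$
Z(cb)\cong Z(u_2b)\cong\cdots\cong Z(u_{n-1}b)\cong\Hom(1,Lb),
$$
where $1$ is the identity $(n-1)$-morphism of $b$. The number $d$ of elements over $e$ is therefore the multiplicity in $Lb$ of the simple summand $1_e$ of $1$.

Whiskering with $b$ is a monoidal functor on $\Omega$, and $1_e\otimes1_e\cong1_e$. Hence $1_e$ has multiplicity at least $d^r$ in $L^{\otimes r}b$. This multiplicity is at most $CN(c)^r$, where $C$ is the largest multiplicity of $1_e$ in $Xb$ for $X$ simple in $\Omega$. Letting $r$ grow gives $d\leq N(c)$.
\end{proof}

Now fix $F:\A\to\B$ with $n\geq3$, and write $Y=Y(F)$. For $\sigma\in Y_p$ and a vertex $v$, let
$$
E_v(\sigma)=\{\rho\in Y_{p+1}\ :\ d_{p+1}\rho=\sigma\text{ and the last vertex of $\rho$ is $v$}\}.
$$
If $p\geq1$ and $0\leq i\leq p$, the face $d_i$ maps $E_v(\sigma)$ to $E_v(d_i\sigma)$.

\begin{lem}\label{lem:rep}
Let $(c_1,\dots,c_p;e)$ be any representative of $\sigma$. Every element of $E_v(\sigma)$ has a representative $(c_1,\dots,c_p,z;f)$ with $f$ over $e$.
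\end{lem}

\begin{proof}
Take any representative $(c'_1,\dots,c'_p,z;f')$, and let $f'$ lie over $e'$. There is a chain of links from $(c';e')$ to $(c;e)$. Its image under $F_\x$ is a chain of links in $\B(Fx_0,Fx_p)$. By Lemma~\ref{lem:lift}(b) for the functor $F(z)\circ-$, it lifts to a chain starting at $f'$. The links of the lifted chain are of the form $(u_1,\dots,u_p,\id_z)$, so they do not change the simplex.
\end{proof}

\begin{prop}\label{prop:onto}
The maps $d_i:E_v(\sigma)\to E_v(d_i\sigma)$ are surjective.
\end{prop}

\begin{proof}
Let $\sigma=[c_1,\dots,c_p;e]$ and $\tau\in E_v(d_i\sigma)$. Represent $\tau$ as in Lemma~\ref{lem:rep}, starting from the induced representative of $d_i\sigma$. Call its last argument $z$ and its idempotent $f$. Let $G$ denote composition with $F(z)$ on the left.

If $0<i<p$, then $f$ lies over $e$, and $[c_1,\dots,c_p,z;f]$ is a preimage of $\tau$.

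Let $i=0$. Put $c=Fc_1$ and $b=F(c_p\cdots c_2)$. Then $e\in S(bc)$ and $f\in S(Gb)$ lie over the same element of $S(b)$. Let $u=b\eta:b\to bcc^L$, where $\eta$ is the unit. The mirror form of Lemma~\ref{lem:mate} identifies
$$
Z(bc)\otimes_{Z(b)}Z(Gb)\longrightarrow Z(F(z)bc)
$$
with $Z(u)\otimes_{Z(b)}Z(Gb)\to Z(Gu)$, which is injective by Lemma~\ref{lem:lift}(a). Since $e\otimes f\neq0$, some $g\in S(F(z)bc)$ lies over both $e$ and $f$. Then $[c_1,\dots,c_p,z;g]$ is a preimage of $\tau$.

Let $i=p$. Put $c=Fc_p$ and $b=F(c_{p-1}\cdots c_1)$. Now $e\in S(cb)$ and $f\in S(Gb)$ lie over the same element of $S(b)$. Let $\eta$ be the unit of $c_p\dashv c_p^R$, and put $u=F(\eta)b:b\to c^Rcb$. Let $a\in Z(u)$ correspond to $e$ under Lemma~\ref{lem:mate}. By Lemma~\ref{lem:lift}(a), $G(a)f\neq0$ in $Z(Gu)$. Hence there is $g\in S(F(z)c^Rcb)$ with
$$
G(a)fg\neq0.
$$
The element $G(a)$ is obtained from $e$ by whiskering with $F(z)c^R$ and applying the target map. Therefore $g$ lies over $e$, and
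$$
\rho=[c_1,\dots,c_p,zc_p^R;g]
$$
satisfies $d_{p+1}\rho=\sigma$. Moreover, $(\id,\dots,\id,z\eta)$ links $(c_1,\dots,c_{p-1},z;f)$ and $(c_1,\dots,c_{p-1},zc_p^Rc_p;g)$, because $fg\neq0$. Thus $d_p\rho=\tau$.
\end{proof}

\begin{prop}\label{prop:bounded}
As $\sigma$ runs over the simplices in the connected component of $v$, the sets $E_v(\sigma)$ are nonempty and of bounded cardinality.
\end{prop}

\begin{proof}
An identity 1-morphism gives an element of $E_v(v)$. By Proposition~\ref{prop:onto}, $E_v(\sigma)$ is nonempty if and only if $E_v(d_i\sigma)$ is. So all these sets are nonempty. If $\rho\in E_v(\sigma)$, then $E_v(\rho)$ maps onto $E_v(\sigma)$. It is therefore enough to find a bound when the last vertex of $\sigma$ is $v$.

Let $x$ be the object underlying $v$. Choose objects $z_1,\dots,z_r$ of $\A(x,x)$ such that every component of $\A(x,x)$ has a point at one of them. Write $\sigma=[c_1,\dots,c_p;e]$ and $b=F(c_p\cdots c_1)$. Take an element $[c_1,\dots,c_p,z;f]$ of $E_v(\sigma)$ with $f$ over $e$.

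Consider the functor $z\mapsto F(z)b$ on $\A(x,x)$. With respect to it, $f$ lies over an element of $S(z)$, and this element is joined by a chain of links to a point at some $z_j$. Lift the chain by Lemma~\ref{lem:lift}(b). The lifted links have the form $(\id,\dots,\id,u)$. An identity links an idempotent only to itself, so all idempotents in the lifted chain lie over $e$. We may thus assume that $z=z_j$. Lemma~\ref{lem:bound} now gives
$$
|E_v(\sigma)|\leq N(Fz_1)+\cdots+N(Fz_r),
$$
and the right-hand side does not depend on $\sigma$.
\end{proof}

\begin{thm}\label{thm:acyclic}
Let $F$ be a functor between finite semisimple $n$-categories, $n\geq3$. For every rational vector space $M$,
$$
H^i(Y(F),M)=0\qquad(i>0).
$$
In particular, $X^\bullet(F)$ has no cohomology in positive degrees.
\end{thm}

\begin{proof}
We work in one connected component and fix a vertex $v$ in it. Let $N$ be the largest value of $|E_v(\sigma)|$, and call $\sigma$ {\it full} if this value is attained. A face of a simplex will always come with its position. If $\sigma$ is a face of $\sigma'$, we have a surjection $E_v(\sigma')\to E_v(\sigma)$. When $\sigma$ is full, it is a bijection and $\sigma'$ is also full.

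Call $\rho$ a {\it prolongation} of $\sigma$ if $\sigma$ is obtained from $\rho$ by deleting some final vertices. Applying Proposition~\ref{prop:onto} to one new vertex at a time, we get the following property.
\begin{quote}
$(*)$ If $\sigma$ is a face of $\sigma'$ and $\rho$ is a prolongation of $\sigma$, then $\sigma'$ has a prolongation $\rho'$ in which the vertices of $\sigma$ and the new vertices span the face $\rho$.
\end{quote}

Every $\sigma$ has a full prolongation. Indeed, let $\omega$ be a full simplex and $w$ its first vertex. By Proposition~\ref{prop:bounded} there is $\sigma'\in E_w(\sigma)$. Now $w$ is a face of $\sigma'$ and $\omega$ is a prolongation of $w$. By $(*)$, some prolongation of $\sigma'$ has $\omega$ as a face, and hence is full.

Choose a full simplex $\sigma'$ having $\sigma$ as a face. Let $\mu_\sigma$ be the image in $E_v(\sigma)$ of the uniform probability measure on $E_v(\sigma')$. This does not depend on the choice. To see it, fix a full prolongation $\rho$ of $\sigma$ and take $\rho'$ as in $(*)$. The maps
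$$
E_v(\sigma')\longleftarrow E_v(\rho')\longrightarrow E_v(\rho)
$$
are bijections over $E_v(\sigma)$, so $\sigma'$ and $\rho$ give the same measure. It follows that $d_i$ carries $\mu_\sigma$ to $\mu_{d_i\sigma}$ for every $i$.

The measures $\mu_\sigma$ take rational values, so we may define an operator of degree $-1$ on cochains by
$$
(h\varphi)(\sigma)=\sum_{\rho\in E_v(\sigma)}\mu_\sigma(\rho)\varphi(\rho).
$$
For $\varphi$ of degree $p\geq1$ and $\sigma\in Y_p$, we obtain
\begin{align*}
(h\delta\varphi)(\sigma)&=\sum_{i=0}^p(-1)^i(h\varphi)(d_i\sigma)+(-1)^{p+1}\varphi(\sigma)\\
&=(\delta h\varphi)(\sigma)+(-1)^{p+1}\varphi(\sigma).
\end{align*}
Thus every cocycle of positive degree is a coboundary.
\end{proof}

\section{Rigidity of 2-categories and pseudofunctors}

In this section $n=2$. The argument is that of \cite{ENO}. Some care is needed because we allow infinitely many objects and want the whole homotopy type of the space of descents.

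\begin{lem}\label{lem:orbit}
Let a linear algebraic group $G$ over $k$ act on a $k$-scheme $U$ of finite type. Let $\xi\in U(R)$ have reduction $\bar\xi\in U(K)$. If the tangent map $\mathrm{Lie}(G_K)\to T_{\bar\xi}U_K$ is surjective, then $\xi\in G(R)\,U(k)$.
\end{lem}

\begin{proof}
The orbit of $\bar\xi$ is a smooth locally closed subscheme with the same tangent spaces as $U_K$. Hence it is an open subscheme. It contains a point $\xi_0\in U(k)$, because these points are dense. So $G\xi_0$ is an open subscheme of $U$, and $\xi$ factors through it since $R$ is local. Finally, $\xi$ lifts along the smooth surjection $G\to G\xi_0$ since $R$ is strictly henselian.
\end{proof}

Let $F:\A\to\B$ be a pseudofunctor between finite semisimple 2-categories over $K$. Fix a finite set $S_0$ of objects containing a point of each component of $\A$. The {\it support} of a sequence of objects is the set of its entries outside $S_0$. For a finite set $T$ of objects disjoint from $S_0$, let
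$$
X_T^\bullet\subset X^\bullet(F|_{S_0\cup T})
$$
be the subcomplex of cochains that vanish on all sequences whose support is not $T$.

\begin{lem}\label{lem:support}
The cohomology of $X_\emptyset^\bullet$ is $K^{\pi(F)}$, in degree zero. If $T\neq\emptyset$, then $X_T^\bullet$ is acyclic.
\end{lem}

\begin{proof}
Being linked is already an equivalence relation on the points of $F$. It is symmetric because of adjoints. It is transitive because, in a multifusion category, a product of nonzero objects over a simple summand of the unit is nonzero. By Lemma~\ref{lem:lift}(b), every class has a point at an object of $S_0$. Hence $\pi(F|_{S_0\cup T})=\pi(F)$ for every $T$.

Together with (\ref{eq:ENO}), this proves the first claim and shows that restriction $X^\bullet(F|_{S_0\cup T})\to X^\bullet_\emptyset$ is a quasi-isomorphism. Its kernel has a finite filtration with quotients $X^\bullet_{T'}$, for $\emptyset\neq T'\subset T$. The second claim follows by induction on $|T|$.
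\end{proof}

\begin{prop}\label{prop:two}
Every finite semisimple 2-category over $R$ is equivalent to $\A_R$ for some finite semisimple $\A$ over $k$. If $\A$ and $\B$ are finite semisimple over $k$, the map $\Map(\A,\B)\to\Map(\A_R,\B_R)$ is bijective on $\pi_0$ and $\pi_1$. On $\pi_2$ at $F$, it is the inclusion $(k^\times)^{\pi(F)}\subset(R^\times)^{\pi(F)}$.
\end{prop}

\begin{proof}
The description of $\pi_2$ is the definition of an invertible modification of $\id_F$. For the rest, note that finite semisimple categories over $R$, and functors between them, are determined by multiplicities. So they come from $k$. What remains to be descended is, in turn, the data in the following table.
\begin{center}
\begin{tabular}{c|l|l}
$q$ & data & changed by automorphisms of\\ \hline
3 & associators of a 2-category & the composition functors\\
2 & constraints of a pseudofunctor & its functors on hom-categories\\
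1 & 2-cells of a pseudonatural equivalence & its component 1-morphisms\\
0 & an invertible modification & its source
\end{tabular}
\end{center}
In each row, the underlying structure has already been descended. Units require no separate treatment, since their existence and their preservation are conditions on multiplicities.

The data in row $q$ are indexed by sequences $(x_0,\dots,x_q)$ and satisfy polynomial equations over $k$. Linearize these equations at the reduction of the given data. The result is the cocycle condition in degree $q$ of the complex $X^\bullet(F)$, and the infinitesimal changes in the last column are the coboundaries \cite{CY,Ye,El1,ENO}. Here $F$ is the reduction of the pseudofunctor concerned, or the identity if $q=3$. For $q=0$ the group of changes is $\mathbb G_m^{\pi(F)}$, whose Lie algebra is the space of all 0-cocycles.

We descend the data by induction on the cardinality of the support $T$. Suppose that the data on all proper subsets of $T$ are defined over $k$, and keep them fixed. The possible data with support $T$ form a $k$-scheme of finite type. The changes with support $T$ form a product of general linear groups acting on it. (For $q=0$, this group is $\mathbb G_m^{\pi(F)}$ if $T=\emptyset$ and is trivial otherwise.) By Lemma~\ref{lem:support}, the hypothesis of Lemma~\ref{lem:orbit} holds. So a change over $R$ makes the data with support $T$ defined over $k$. It affects only sequences whose support contains $T$. Each sequence is therefore affected finitely many times, and all the data descend.

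Row 3 and Lemma~\ref{lem:basic} give the first claim. Row 2 gives surjectivity on $\pi_0$. Row 1 gives injectivity on $\pi_0$ and surjectivity on $\pi_1$. Row 0 gives injectivity on $\pi_1$.
\end{proof}

\section{Higher-order obstructions}

To pass from $n-1$ to $n$, we must lift enriched categories and functors along a change of the enriching category. We use the obstruction theory of Stasheff \cite{St}, as developed in \cite{Ro,An}. The proof that the obstructions are cocycles is the analogue of the argument with the cube in the last section of \cite{El2}.

\begin{defn}
Let $m\geq1$. A monoidal functor $t:\V\to\W$ between monoidal $\infty$-categories is an {\sl $m$-extension} if it is essentially surjective and, for all $a,b\in\V$ and $f:ta\to tb$, the fibre of $\Map(a,b)\to\Map(ta,tb)$ at $f$ is an Eilenberg--Mac\,Lane space $K(M(f),m)$ with $M(f)$ abelian.
\end{defn}

Such a functor is an equivalence on homotopy categories. No base points are needed to define the groups $M(f)$. For a $\V$-category $\A$, we write $t\A$ for the complete $\W$-category obtained from it.

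Given a $\W$-functor $F:t\A\to t\B$, define $F_\x$ as in (\ref{eq:Fx}) and put
$$
M^p(F)=\prod_{\x=(x_0,\dots,x_p)}M(F_\x).
$$
These groups form a cochain complex. The inner cofaces precompose with the composition of $\A$. The outer ones tensor with $F$ on a first or last hom-object and then compose in $\B$. Since the fibres are connected, the choice of lifts of these morphisms to $\V$ does not matter. In particular, $M^\bullet(\id_\C)$ is defined for any $\W$-category $\C$, once its hom-objects have been lifted to $\V$.

We recall the foundations needed below. A $\V$-category with a given set of objects is an algebra in $\V$ over a coloured planar operad, with one colour for each pair of objects and one operation for each sequence \cite{GH}. Equivalently, it is an associative algebra in a monoidal $\infty$-category of matrices \cite{Hi}. By \cite[Theorem 5.4.3.8]{Lu}, unital algebras and their morphisms are the same as nonunital algebras having units up to homotopy and the morphisms preserving them. These are conditions in the homotopy category, so they hold for any lift along $t$. We may therefore ignore units.

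We may also model $\infty$-operads by topological operads \cite{CM,CHH}. The nonunital operad above then has a cellular resolution with one generating cell for each sequence $(x_0,\dots,x_p)$, $p\geq2$. This cell is the associahedron $\mathcal K_p$, of dimension $p-2$. For a functor between two given categories, one attaches the multiplihedra $\mathcal J_p$, $p\geq1$, of dimension $p-1$ \cite{BV,St}.

\begin{prop}\label{prop:obstruction}
Let $t:\V\to\W$ be an $m$-extension.
\begin{itemize}
\item[(a)] A $\W$-category $\C$ with $H^{m+3}(M^\bullet(\id_\C))=0$ is equivalent to $t\A$ for some $\V$-category $\A$.
\item[(b)] Let $F:t\A\to t\B$ satisfy $H^i(M^\bullet(F))=0$ for all $i>0$. Then the fibre $L$ of $\Map(\A,\B)\to\Map(t\A,t\B)$ at $F$ is a $K(H^0(M^\bullet(F)),m+1)$. The inclusion $\pi_{m+1}L\subset M^0(F)$ is given by evaluation on objects.
\end{itemize}
\end{prop}

\begin{proof}
(a) Lift the hom-objects, and pull $t$ back along the algebra $\C$. We get a topological operad $P$ whose space of operations for the sequence $\x$ is a $K(M((\id_\C)_\x),m)$. We must map the associahedra to $P$, compatibly with composition.

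We do so by induction on $p$. Since $\partial\mathcal K_p$ is a sphere of dimension $p-3$, the only obstruction occurs for $p=m+3$. It is a cochain $o\in M^{m+3}(\id_\C)$.

At that stage, the map is defined on the $m$-skeleton of $\mathcal K_{p+1}$. It is also defined on all facets except those which are products of $\mathcal K_p$ and $\mathcal K_2$. There are $p+2$ such facets, and their obstructions are the $p+2$ cofaces of $o$. In the boundary of $\mathcal K_{p+1}$ they occur with alternating signs. The obstructions over all facets of a cell add up to zero, so $\delta o=0$.

By the same description of the facets of $\mathcal K_p$, changing the map inside the cells $\mathcal K_{p-1}$ by a cochain $c$ changes $o$ by $\pm\delta c$. The hypothesis allows us to make $o$ vanish, and the map then extends to all cells.

(b) Evaluation on the chosen set of objects gives a map $L\to L_0$, where $L_0$ is the product of the fibres of $\iota\B\to\iota(t\B)$ at the objects $Fx$. Each of these fibres is nonempty and connected, because objects and equivalences lift. By completeness, its loop space is the space of lifts of the identity of $Fx$. Hence $L_0$ is a $K(M^0(F),m+1)$.

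Let $L_1$ be the fibre of $L\to L_0$. It is the space of lifts of $F$ with a prescribed effect on objects. As in (a), it is the space of compatible maps from the cells $\mathcal J_p$ to the spaces $K(M(F_\x),m)$.

Let $j\geq-1$, and consider the problem of extending a map $S^j\to L_1$ to the disc $D^{j+1}$. For $j=-1$, this asks whether $L_1$ is nonempty. We extend over the cells $D^{j+1}\times\mathcal J_p$, of dimension $j+p$, by induction on $p$. There is no obstruction if $j>m$. Otherwise there is just one, a cochain of degree $p=m+1-j$.

The facets of $\mathcal J_{p+1}$ that involve $\mathcal J_p$ are the $p$ facets $\mathcal J_p\times\mathcal K_2$ and the facets $\mathcal K_2\times\mathcal J_1\times\mathcal J_p$ and $\mathcal K_2\times\mathcal J_p\times\mathcal J_1$. They give the inner and outer cofaces. (For $p=1$ the last two facets coincide, and each factor $\mathcal J_1$ gives one coface.) As in (a), the obstruction is a cocycle, and for $p\geq2$ it can be changed by any coboundary.

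It follows that $L_1$ is nonempty and $\pi_jL_1=0$ for $j\neq m$. For $j=m$, the obstruction is the restriction to the cells $\mathcal J_1$. So restriction to hom-objects embeds $\pi_mL_1$ in the group of 1-cocycles. We are left with an exact sequence
$$
0\longrightarrow\pi_{m+1}L\longrightarrow M^0(F)\stackrel{\partial}{\longrightarrow}\pi_mL_1\longrightarrow\pi_mL\longrightarrow0.
$$
A family of automorphisms $g_x$ of the lifted objects acts on hom-objects by $c\mapsto g_y\,c\,g_x^{-1}$. Hence $\partial$, followed by the embedding in $M^1(F)$, is $\pm\delta$. Since $H^1=0$, the map $\partial$ is onto. Its kernel is $H^0(M^\bullet(F))$.
\end{proof}

\section{Rigidity in all dimensions}

Let $\V_n(R)\subset\Cat_n(R)$ be the full subcategory of finite semisimple $n$-categories. It is monoidal by Lemma~\ref{lem:basic}. It is also a full subcategory of the $\infty$-category of categories enriched in $\V_{n-1}(R)$.

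\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic zero, $R$ a strictly henselian local $k$-algebra, $Q=R^\times/k^\times$, and $n\geq2$.
\begin{itemize}
\item[(i)] Every finite semisimple $n$-category over $R$ is equivalent to $\A_R$ for a finite semisimple $n$-category $\A$ over $k$.
\item[(ii)] Let $\A$ and $\B$ be finite semisimple over $k$, and let $F:\A_R\to\B_R$ be any functor. The fibre of
$$
\Map(\A,\B)\longrightarrow\Map(\A_R,\B_R)
$$
at $F$ is a $K(Q^{\pi(F)},n-1)$. In particular, it is nonempty and connected.
\end{itemize}
Consequently, $\V_n(k)\to\V_n(R)$ is an equivalence on homotopy categories.
\end{thm}

\begin{proof}
We argue by induction on $n$, adding the following description of the groups in (ii).
\begin{itemize}
\item[(iii)] If $\A=\one$ and $F$ is an object $b$, the identification with $Q^{S(b)}$ is induced by the connecting map from $\pi_n(\iota\B_R,b)=(R^\times)^{S(b)}$; see (\ref{eq:pin}). For general $\A$, evaluation on objects identifies $\pi_{n-1}$ of the fibre with the subgroup $Q^{\pi(F)}$ of $\prod_xQ^{S(Fx)}$.
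\end{itemize}
For $n=2$, all three statements follow from Proposition~\ref{prop:two} and the long exact homotopy sequence.

Let $n\geq3$. By induction, $t:\V_{n-1}(k)\to\V_{n-1}(R)$ is an $m$-extension with $m=n-2$ and $M(f)=Q^{\pi(f)}$.

We need to know how these groups depend on $f$. By (iii), this can be read off on objects, where the connecting map is natural. Precomposing $f$ with a functor pulls functions back along the evident map of points. Postcomposing with a functor, or tensoring with one, pulls them back along the map that sends an idempotent to the one over which it lies. These are the maps defining the faces of $Y$. Thus, for a functor $F$ between finite semisimple $n$-categories over $R$, with reduction $F_K$,
$$
M^\bullet(F)=C^\bullet(Y(F_K),Q).
$$
As $Q$ is a rational vector space, Theorem~\ref{thm:acyclic} shows that this complex has no cohomology in positive degrees. By (\ref{eq:H0}), its $H^0$ is $Q^{\pi(F)}$.

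Proposition~\ref{prop:obstruction}(a), applied to a finite semisimple $n$-category over $R$, now gives an $n$-category $\A$ over $k$ from which it comes. It is finite semisimple by Lemma~\ref{lem:basic}, which proves (i). Proposition~\ref{prop:obstruction}(b) gives (ii) and the second half of (iii).

Finally, the loop space of the fibre of $\iota\B\to\iota\B_R$ at $b$ is the corresponding fibre for the object $\id_b$ of $\B(b,b)$. So the first half of (iii) follows from the same statement for $n-1$.
\end{proof}

\begin{cor}\label{cor:rigid}
Let $\A$ be a finite semisimple $n$-category over $k$, and let $R$ be a henselian local $k$-algebra with residue field $k$, such as $k[[h]]$ or $k[h]/(h^r)$. Every $n$-category over $R$ with reduction $\A$ is equivalent to $\A_R$, by an equivalence reducing to the identity. Likewise, every deformation of a functor between finite semisimple $n$-categories is trivial.
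\end{cor}

\begin{proof}
By the theorem, the deformation is equivalent to $\A'_R$ for some $\A'$ over $k$. Reduction gives an equivalence $\A'\simeq\A$. Extend it to $R$ and compose. The argument for functors is the same.
\end{proof}

\begin{cor}\label{cor:Qbar}
Every finite semisimple $n$-category over $K$, and every functor between two of them, is defined over $\Qbar$, uniquely up to equivalence. In particular, their classification is the same over all algebraically closed fields of characteristic zero.
\end{cor}

\begin{proof}
Take $k=\Qbar$ and $R=K$.
\end{proof}

\begin{cor}\label{cor:families}
Let $D$ be a finitely generated commutative $k$-algebra with connected spectrum. Let $\A$ be an $n$-category over $D$ whose fibres $\A_s$ at closed points are finite semisimple. Then all these fibres are equivalent.
\end{cor}

\begin{proof}
It suffices to compare two closed points $s,s'$ on one irreducible component. Let $K$ be an algebraic closure of its function field. The map $D\to K$ factors through the henselization of $D$ at $s$, so $\A_K\simeq(\A_s)_K$ by Corollary~\ref{cor:rigid}. The same holds for $s'$. Theorem~\ref{thm:main} with $R=K$ gives $\A_s\simeq\A_{s'}$.
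\end{proof}

Call a monoidal $n$-category {\it multifusion} if it is finite semisimple and its objects have left and right duals. Recall that $E_j$-monoidal means monoidal, braided and sylleptic for $j=1,2,3$.

\begin{cor}
Let $n,j\geq1$ and $n+j\geq3$. Extension of scalars from $k$ to $R$ is a bijection on equivalence classes of $E_j$-monoidal multifusion $n$-categories and of $E_j$-monoidal functors between them. Hence the three preceding corollaries hold for these structures.
\end{cor}\begin{proof}
Iterated delooping identifies $E_j$-monoidal $n$-categories with the pointed $(n+j)$-categories having one morphism, up to equivalence, in each dimension less than $j$ \cite[\S6.3]{GH}. The multifusion ones are those with finite semisimple delooping.

By the theorem, such a delooping descends to $k$. It keeps its equivalence classes of morphisms in these dimensions, by the proof of Lemma~\ref{lem:basic}, and its base point lifts by (ii). The space of descents of a pointed functor is the fibre of a map between two of the spaces in (ii), one for the functor and one for the base point. Both are simply connected, since $n+j-1\geq2$. So this fibre is nonempty and connected.
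\end{proof}

\begin{rem}
{\rm Section 4 does not use the characteristic. It enters through (\ref{eq:ENO}) and through the properties of $Q$. For fusion categories of global dimension zero in positive characteristic, (\ref{eq:ENO}) can fail, and our method says nothing about them.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{An}
V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

\bibitem{AGP}
T.A.~Azzouz, M.~Ghosh and S.~Palcoux, \emph{Local Ocneanu rigidity for separable algebra objects}, arXiv:2609.10440.

\bibitem{BV}
J.M.~Boardman and R.M.~Vogt, \emph{Homotopy invariant algebraic structures on topological spaces}, Lecture Notes in Math., vol.~347, Springer, 1973.

\bibitem{Ch}
Y.~Chen, \emph{Deformation theory of $\mathbb E_n$-monoidal categories}, arXiv:2602.21431.

\bibitem{CHH}
H.~Chu, R.~Haugseng and G.~Heuts, \emph{Two models for the homotopy theory of $\infty$-operads}, J. Topol. \textbf{11} (2018), 857--873.

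\bibitem{CM}
D.-C.~Cisinski and I.~Moerdijk, \emph{Dendroidal sets and simplicial operads}, J. Topol. \textbf{6} (2013), 705--756.

\bibitem{CF}
L.~Crane and I.B.~Frenkel, \emph{Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases}, J. Math. Phys. \textbf{35} (1994), 5136--5154.

\bibitem{CY}
L.~Crane and D.~Yetter, \emph{Deformations of (bi)tensor categories}, Cahiers Topologie G\'eom. Diff\'erentielle Cat\'eg. \textbf{39} (1998), 163--180.

\bibitem{Da}
A.~Davydov, \emph{Twisting of monoidal structures}, arXiv:q-alg/9703001.

\bibitem{D+}
T.~D\'ecoppet, P.~Huston, T.~Johnson-Freyd, D.~Nikshych, D.~Penneys, J.~Plavnik, D.~Reutter and M.~Yu, \emph{The classification of fusion 2-categories}, arXiv:2411.05907.

\bibitem{DR}
C.L.~Douglas and D.J.~Reutter, \emph{Fusion 2-categories and a state-sum invariant for 4-manifolds}, arXiv:1812.11933.

\bibitem{El1}
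J.~Elgueta, \emph{Cohomology and deformation theory of monoidal 2-categories I}, Adv. Math. \textbf{182} (2004), 204--277.

\bibitem{El2}
J.~Elgueta, \emph{2-cosemisimplicial objects in a 2-category, permutohedra and deformations of pseudofunctors}, arXiv preprint, 2003.

\bibitem{ENO}
P.~Etingof, D.~Nikshych and V.~Ostrik, \emph{On fusion categories}, Ann. of Math. \textbf{162} (2005), 581--642.

\bibitem{FGSW}
M.~Faitg, A.M.~Gainutdinov, C.~Schweigert and J.-O.~Willprecht, \emph{Deformations of mixed associators in module categories}, arXiv:2604.00837.

\bibitem{GHS}
A.M.~Gainutdinov, J.~Haferkamp and C.~Schweigert, \emph{Davydov--Yetter cohomology, comonads and Ocneanu rigidity}, Adv. Math. \textbf{414} (2023), 108853.

\bibitem{GJF}
D.~Gaiotto and T.~Johnson-Freyd, \emph{Condensations in higher categories}, arXiv:1905.09566.

\bibitem{GH}
D.~Gepner and R.~Haugseng, \emph{Enriched $\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. \textbf{279} (2015), 575--716.

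\bibitem{Hi}
V.~Hinich, \emph{Yoneda lemma for enriched $\infty$-categories}, Adv. Math. \textbf{367} (2020), 107129.

\bibitem{Iw}
I.~Iwanari, \emph{Categorified Koszul duality and deformation theory of higher categories}, arXiv:2611.23899.

\bibitem{JF}
T.~Johnson-Freyd, \emph{On the classification of topological orders}, Comm. Math. Phys. \textbf{393} (2022), 989--1033.

\bibitem{JFY}
T.~Johnson-Freyd and M.~Yu, \emph{Fusion 2-categories with no line operators are grouplike}, Bull. Aust. Math. Soc. \textbf{104} (2021), 434--442.

\bibitem{KZ}
L.~Kong and H.~Zheng, \emph{Categories of quantum liquids I}, arXiv:2011.02859.

\bibitem{Lu}
J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{Ro}
A.~Robinson, \emph{Obstruction theory and the strict associativity of Morava $K$-theories}, in: Advances in Homotopy Theory, London Math. Soc. Lecture Note Ser., vol.~139, Cambridge University Press, 1989, pp.~143--152.

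\bibitem{St}
J.~Stasheff, \emph{$H$-spaces from a homotopy point of view}, Lecture Notes in Math., vol.~161, Springer, 1970.

\bibitem{Ye}
D.~Yetter, \emph{Functorial knot theory}, Series on Knots and Everything, vol.~26, World Scientific, 2001.

\end{thebibliography}
\end{document}
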